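\documentclass[a4paper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Draw}{\mathrm{Draw}}
\newcommand{\calH}{\mathcal{H}}

\title{Online and Semi-Online Bipartite Matching\\ with Reusable Resources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study bipartite matching with \emph{reusable} resources: a matched offline node is busy for a fixed duration and can then be matched again. We give a randomized online algorithm with competitive ratio $1-1/e$ for unit capacities and arbitrary weights on the offline nodes. This ratio is optimal. It improves on the ratio $0.589$ of Delong, Farhadi, Niazadeh, Sivan, and Udwani.

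We then turn to the unweighted semi-online problem, in which some requests are known in advance and these alone achieve a $1-\delta$ fraction of the optimum. Without knowing $\delta$, our algorithm has competitive ratio $1-\delta+(1-1/e)\max(0,2\delta-1)$. For every $\delta$, this is the best ratio of any algorithm that is optimal when all requests are known. In particular, the bound $1-\delta e^{-\delta}$ of semi-online fractional matching does not survive reuse.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Competitive analysis usually assumes that an algorithm knows nothing about the future. In many allocation problems this is only partly true: some demand is booked or forecast, and the rest arrives without warning. Kumar, Purohit, Schild, Svitkina, and Vee~\cite{KPSSV} introduced the \emph{semi-online} model for such problems. The input has a predicted part and an adversarial part, and a parameter $\delta$ measures the share of the optimum that the predicted part cannot supply. For bipartite matching they showed that the best fractional ratio is $1-\delta e^{-\delta}$, using a hardness result of~\cite{EKM}. They conjectured that integral algorithms can do equally well, and asked whether this function is as common in semi-online problems as $1-1/e$ is in online ones.

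Their integral algorithms first commit to a matching of the predicted nodes. They then run RANKING~\cite{KVV} on the remaining offline nodes, using a random order drawn after the commitment. But the resources for which bookings and walk-ins are typically mixed, such as rooms, vehicles, and servers, come back after use. Commitments are then made and released all the time, and there is no natural moment at which to draw a fresh order. With such resources, even the purely online end of the model has been unresolved.

\paragraph{Reusable Resources.}

We consider the model of Delong et al.~\cite{DFNSU}. The offline nodes are resources, each with a single copy, and the online nodes are requests. A resource matched at time $t$ is busy until time $t+D$, where $D$ is the same for all resources. Classical online matching is the case $D=\infty$, so no algorithm has a ratio above $1-1/e$~\cite{KVV}. The greedy algorithm has ratio $1/2$~\cite{GGISUW}. The ratio $1-1/e$ can be reached fractionally, or in the limit when every resource has many copies~\cite{FNS,GIU}. For single copies, the best ratio known to us is $0.589$. It is obtained in~\cite{DFNSU} by redrawing the order used by RANKING once every $D$ time units. This left open whether reuse makes integral matching harder.

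\paragraph{Main Results.}

We show that it does not. The \emph{Lazy Reranking} algorithm of Section~\ref{sec:lazy} is $(1-1/e)$-competitive. The guarantee allows weights on the resources and holds against the best fractional solution. The algorithm runs in polynomial time and does not need to know $D$. Its rule is short: a resource that loses a request is barred from the ranks with which it would have won, until the winner comes back.

In Section~\ref{sec:semi} we combine this algorithm with a plan for the predicted requests. For the unweighted semi-online problem we obtain the ratio
\begin{equation}\label{eq:rho}
\rho(\delta) \;=\; 1-\delta+\Big(1-\frac1e\Big)\max(0,\,2\delta-1).
\end{equation}
As in~\cite{KPSSV}, the algorithm does not know $\delta$, and its ratio equals the offline bound $1$ at $\delta=0$ and the online bound $1-1/e$ at $\delta=1$. Unlike $1-\delta e^{-\delta}$, the function $\rho$ is not monotone: it falls to $1/2$ at $\delta=1/2$. Section~\ref{sec:hard} shows that this is unavoidable. No algorithm that is optimal in the absence of adversarial requests beats $\rho(\delta)$ at any $\delta$. Reuse therefore costs nothing in the online model, but it changes the answer in the semi-online model.

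\paragraph{Extensions.}

In Section~\ref{sec:ext} we consider algorithms that are told $\delta$. These can achieve $\max(1-\delta,\,1-1/e)$, and for $\delta\le 1/5$ we show that not even a fractional algorithm does better. We also show that the guarantee of Section~\ref{sec:semi} extends to predictions with errors. We leave open the best ratio for a known $\delta\in(1/5,1)$. We also leave open whether $1-1/e$ is achievable when durations depend on the resource or are drawn independently at random; our proof does not cover these cases.

\paragraph{Other Related Work.}

RANKING was extended to weighted offline nodes in~\cite{AGKM}. We follow its primal-dual analysis by Devanur, Jain, and Kleinberg~\cite{DJK}, including the function $e^{y-1}$ and the comparison with a run in which one offline node is deleted. Charging each optimal edge to the preceding $D$ time units is standard for reusable resources. The idea of reranking, analyzed within such a time window, is due to Delong et al.~\cite{DFNSU}. Our contribution is the rule that decides which randomness is renewed, and when.

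Random durations are studied in~\cite{GGISUW,GIU}. See also the recent work of Bei, Tang, and Wu~\cite{BTW} on beating $1/2$ with reusable resources, and the surveys~\cite{HTW,NU}. Poisson processes have been used for online matching in a different way, to correlate the rounding of a given fractional solution~\cite{HPYZ}. Matching with untrusted advice and without reuse is studied in~\cite{MNS,CGLB,CJS}. In particular, Choo et al.~\cite{CGLB} show that an algorithm that is optimal under perfect advice has worst-case ratio at most $1/2$. Our hardness result exhibits a similar barrier although every prediction is correct. Its instance adapts the one used in~\cite{KPSSV} for agnostic algorithms.

\section{Model}
\label{sec:model}

The input is a bipartite graph $G=(U,V,E_G)$. The \emph{resources} $U$ are known in advance, and resource $u$ has weight $w_u>0$. The \emph{requests} $V$ are numbered $1,2,\ldots$ in order of arrival. Request $v$ arrives at time $t_v$ and reveals its set of neighbors $\Gamma(v)$. It must at once be matched to an available neighbor or dropped. Matching $v$ to $u$ earns $w_u$ and keeps $u$ busy during $[t_v,f_v)$. The input is fixed independently of the algorithm's random choices.

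In the standard model $f_v=t_v+D$, and our hardness results use only this case. Our algorithms need only that $t_v<f_v\le\infty$ and that both $t_v$ and $f_v$ are non-decreasing in $v$. In other words, requests end in the order in which they arrive.

The \emph{window} of request $v$ is the set of requests in progress when it arrives,
\[
W_v=\{s\le v \;:\; f_s>t_v\}.
\]

\begin{lemma}\label{lem:window}
Windows have the following properties.
\begin{enumerate}
\item[(i)] $W_v$ is a set of consecutive requests, the last of which is $v$. Every request $s$ that precedes $W_v$ has $f_s\le t_v$.
\item[(ii)] For every request $s$, the set $\{v : s\in W_v\}$ is contained in a single window.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $f_s$ is non-decreasing and $f_v>t_v$. For (ii), let $z$ be the last request with $s\in W_z$. If $s\in W_v$, then $s\le v\le z$ and $f_v\ge f_s>t_z$, so $v\in W_z$.
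\end{proof}

Two requests overlap in time exactly when they lie in a common window. Accordingly, a \emph{fractional matching} is a non-negative vector $x$ on the edges such that
\begin{equation}\label{eq:lp}
\sum_{u} x_{uv}\le 1 \quad\text{for all } v\in V,
\qquad\qquad
\sum_{s\in W_v} x_{us}\le 1 \quad\text{for all } u\in U,\ v\in V.
\end{equation}
A \emph{matching} is an integral such vector. We write $\nu(G)$ for the maximum weight $\sum w_u x_{uv}$ of a matching, and $\ALG$ for the weight earned by the algorithm.

In the \emph{semi-online} problem all weights are $1$, and $V$ is partitioned into predicted requests $V_P$ and adversarial requests $V_A$. The algorithm is given the subinstance $H$ on $U$ and $V_P$ in advance, including its times. It is told nothing about $V_A$, and the two kinds of requests may be interleaved arbitrarily. A predicted request is recognized by its time and its neighbors. Following~\cite{KPSSV}, we set $\delta=1-\nu(H)/\nu(G)$.

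\section{Lazy Reranking}
\label{sec:lazy}

This section treats the purely online problem. We explain the idea in Section~\ref{sec:intuition}, give the algorithm in Section~\ref{sec:algorithm}, and analyze it in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm for online bipartite matching with weighted reusable resources such that, for every fractional matching $x$,
\[
\E[\ALG]\;\ge\;\Big(1-\frac1e\Big)\sum_{(u,v)\in E_G} w_u\,x_{uv}.
\]
In particular, the algorithm is $(1-1/e)$-competitive.
\end{theorem}

The constant is optimal. If all requests arrive at the same time, then no resource is reused and the upper bound of~\cite{KVV} applies.

\subsection{Main Ideas and Intuition}
\label{sec:intuition}

Throughout, let $g(y)=e^{y-1}$. In weighted RANKING, each resource $u$ has a uniform rank $y\in[0,1)$ and bids $w_u(1-g(y))$. A request goes to the available neighbor with the highest bid. In the analysis, the request is credited with the winning bid and the resource with the remainder $w_u g(y)$. To bound the credit of an edge $(u,v)$, one uses two facts. First, deleting $u$ cannot raise the winning bid at $v$. Second, the rank of $u$ is uniform and independent of the run without $u$.

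With reuse, the first fact still holds if we start from the state at the beginning of $W_v$, because no resource is matched twice within a window. The difficulty is the second fact. If ranks are never redrawn, then the rank of $u$ has already influenced that state. If they are redrawn on a schedule, then a window can contain a redraw. Resource $u$ then has two chances at a low rank, and a match at a low rank earns it little credit. We need a rank that is fresh at the start of \emph{every} window and is not redrawn inside \emph{any} window.

We come close enough to this by renewing ranks in pieces. A uniform rank is the smallest point of a Poisson process on $[0,1)$ with intensity $1/(1-y)$. When $u$ loses a request, all we learn is that a certain set of ranks contains no point. The algorithm remembers this for the duration of that request and then forgets it. Whatever was learned before a window is forgotten by its end, and nothing learned inside it is forgotten. So within each window, $u$ behaves as if it had a single fresh Poisson process, part of which is hidden for a while by old information. Hiding points can only raise the rank at which $u$ is matched, and this only increases its credit.

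\subsection{The Algorithm}
\label{sec:algorithm}

Let $X$ be a finite union of intervals in $[0,1)$ with $\sup X<1$. We write $\Draw(X)$ for the smallest point of a Poisson process with intensity $1/(1-y)$ on $[0,1)\setminus X$. That is,
\begin{equation}\label{eq:draw}
\Pr[\Draw(X)>y]\;=\;\exp\Big(-\int_{[0,y]\setminus X}\frac{dz}{1-z}\Big).
\end{equation}
In particular, $\Draw(\emptyset)$ is uniform on $[0,1)$.

Each resource $u$ keeps a list of \emph{bans}, initially empty. A ban is a set of ranks. It is created by some request $s$ and is in force until that request ends at time $f_s$. Let $X_u(v)$ be the union of the bans of $u$ that are in force when $v$ arrives, namely those created by requests in $W_v\setminus\{v\}$. Algorithm~\ref{alg:lazy} shows how a request is handled.

\begin{algorithm}[ht]
\DontPrintSemicolon
$A\leftarrow$ the neighbors of $v$ that are available at time $t_v$\;
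\If{$A\ne\emptyset$}{
  \For{$u\in A$}{
    $y_u\leftarrow \Draw(X_u(v))$, using fresh randomness\;
  }
  Match $v$ to the resource $u^*\in A$ with the highest bid $w_{u}(1-g(y_{u}))$\;
  $\beta_v\leftarrow$ the bid of $u^*$\;
  \For{$u\in A\setminus\{u^*\}$}{
    Give $u$ the ban $\{y\in[0,1)\setminus X_u(v) \;:\; w_u(1-g(y))>\beta_v\}$\;
  }
}
\caption{Lazy Reranking: Arrival of Request $v$.}
\label{alg:lazy}
\end{algorithm}

A new ban omits the ranks that are already banned, so \emph{a ban is never extended}. The analysis depends on this. The bans created by $v$ are lifted exactly when the winner of $v$ becomes available again, so the algorithm need not know $f_v$ in advance.

Winning bids are positive, so every ban is bounded away from $1$ and all draws are well defined. Ties have probability zero, and we ignore them. Each request adds at most one interval endpoint to the bans of a resource. Hence $X_u(v)$ is a union of at most $v$ intervals, and~\eqref{eq:draw} can be inverted in one pass over them. The running time is thus polynomial, with the same real arithmetic as in weighted RANKING.

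\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We split the weight of each match into two credits. If $s$ is matched to $u$ with rank $y$, then
\[
\beta_s=w_u(1-g(y)), \qquad \alpha_{us}=w_u\,g(y)=w_u-\beta_s .
\]
All other credits are zero. Thus
\begin{equation}\label{eq:split}
\ALG=\sum_s\beta_s+\sum_{u,s}\alpha_{us}.
\end{equation}

Fix a request $v$. Call a request \emph{old} if it precedes $W_v$, and call its match and its bans old as well. We condition on the history $\calH$ of the algorithm on the old requests. This fixes the following for each $s\in W_v$ and each resource $r$.
\begin{itemize}
\item The union $O_r(s)$ of the old bans of $r$ that are in force at time $t_s$.
\item Whether $r$ is \emph{eligible} for $s$, meaning that $r\in\Gamma(s)$ and $r$ is not busy with an old request at time $t_s$.
\end{itemize}
By Lemma~\ref{lem:window}(i), every old request has ended by time $t_v$. Therefore
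\begin{equation}\label{eq:clean}
O_r(v)=\emptyset \text{ for all } r, \qquad\text{and every } r\in\Gamma(v) \text{ is eligible for } v.
\end{equation}

We now define a process on $W_v$ that draws all its randomness at the start. We call it the \emph{frozen process}. Each resource $r$ receives an independent Poisson process $\Pi_r$ on $[0,1)$ with intensity $1/(1-y)$. Its rank for request $s$ is
\[
y_r(s)=\min\big(\Pi_r\setminus O_r(s)\big),
\]
and its bid is $w_r(1-g(y_r(s)))$. The requests of $W_v$ are handled in order. The \emph{candidates} for $s$ are the resources that are eligible for $s$ and have not been matched earlier in $W_v$. The candidate with the highest bid wins, if there is one.

The \emph{transcript} of a run lists the winner, if any, and the winning bid of each request in $W_v$. It determines the credits $\beta_s$ and $\alpha_{us}$ for $s\in W_v$.

\begin{lemma}\label{lem:frozen}
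Given $\calH$, the transcript of Algorithm~\ref{alg:lazy} and the transcript of the frozen process have the same distribution.
\end{lemma}

\begin{proof}
Every request of $W_v$ ends after time $t_v$. So no match or ban created inside the window expires before the window is over. Hence, when $s\in W_v$ arrives, the available neighbors in the algorithm are exactly the candidates for $s$, and
\[
X_r(s)=O_r(s)\cup N_r(s),
\]
where $N_r(s)$ is the union of the bans given to $r$ by earlier requests of $W_v$. The candidates and the sets $N_r(s)$ are functions of $\calH$ and the transcript before $s$. We use the same functions to define $N_r(s)$ in the frozen process.

We prove the following invariant of the frozen process by induction on $s$.
\begin{quote}
Given the transcript before $s$, the sets $\Pi_r$ of the resources not yet matched in $W_v$ are independent. Each has no point in $N_r(s)$ and is a Poisson process with intensity $1/(1-y)$ on $[0,1)\setminus N_r(s)$.
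\end{quote}
It holds for the first request, where $N_r(s)=\emptyset$. Suppose it holds for $s$. Then the ranks $y_r(s)$ of the candidates are independent, and $y_r(s)$ is distributed as $\Draw(O_r(s)\cup N_r(s))$. This is how the algorithm draws them. So the next entry of the transcript has the same conditional distribution in both runs.

If there is no candidate, nothing changes. Otherwise, condition on the winner being $r^*$ with bid $\beta$. This is a condition on $\Pi_{r^*}$ together with a separate condition on each other candidate $r$, namely that its bid is below $\beta$. Up to an event of probability zero, the latter says that $\Pi_r$ has no point in
\[
\big\{y\in[0,1)\setminus (O_r(s)\cup N_r(s)) \;:\; w_r(1-g(y))>\beta\big\}.
\]
This set is exactly the new ban of $r$. A Poisson process conditioned to have no point in a set is unchanged outside that set. Nothing is learned about resources that are not candidates, and $r^*$ is now matched. So the invariant holds for the next request.
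\end{proof}

Next, fix a neighbor $u$ of $v$. The \emph{reduced process} is the frozen process with $u$ deleted and with the same sets $\Pi_r$ for $r\ne u$. Let $\beta^-$ be its winning bid at $v$, or $0$ if it leaves $v$ unmatched.

\begin{lemma}\label{lem:monotone}
In the frozen process, $\beta_v\ge\beta^-$.
\end{lemma}

\begin{proof}
Let $F_s$ and $F^-_s$ be the sets of resources not yet matched in $W_v$ when $s$ arrives, in the frozen and the reduced process respectively. We claim that $F^-_s\subseteq F_s$. This is true for the first request. Suppose it is true for $s$. If the frozen process leaves $s$ unmatched, or matches it to a resource outside $F^-_s$, then the inclusion persists. Otherwise it matches $s$ to some $r\in F^-_s$. Eligibility and bids are the same in both processes, so $r$ is also the best candidate in $F^-_s$. It is then removed from both sets.

Hence every candidate for $v$ in the reduced process is a candidate in the frozen process, with the same bid.
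\end{proof}

\begin{lemma}\label{lem:edge}
For every edge $(u,v)$,
\[
\E\Big[\beta_v+\sum_{s\in W_v}\alpha_{us}\;\Big|\;\calH\Big]\;\ge\;\Big(1-\frac1e\Big)w_u .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:frozen} we may work in the frozen process. Condition further on $\Pi_r$ for all $r\ne u$, which fixes $\beta^-$. Let $\theta$ be the smallest number in $[0,1]$ with $w_u(1-g(\theta))\le\beta^-$. It exists because $g(1)=1$. By Lemma~\ref{lem:monotone},
\begin{equation}\label{eq:beta}
\beta_v\ge w_u(1-g(\theta)).
\end{equation}

Let $Y=\min\Pi_u$, which is uniform on $[0,1)$. We claim that if $Y<\theta$, then $u$ is matched to some request of $W_v$. Suppose $u$ is not matched in $W_v$ before $v$. Then the frozen and reduced processes make the same decisions before $v$. By~\eqref{eq:clean}, $u$ is a candidate for $v$ and $y_u(v)=Y$. Its bid $w_u(1-g(Y))$ exceeds $\beta^-$, so it wins $v$. This proves the claim.

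Whichever request $u$ wins, its rank there is a point of $\Pi_u$ and is therefore at least $Y$. Since $g$ is increasing, $\sum_{s\in W_v}\alpha_{us}\ge w_u g(Y)$ whenever $Y<\theta$. Taking the expectation over $\Pi_u$ gives
\[
\E\Big[\sum_{s\in W_v}\alpha_{us}\Big]\;\ge\; w_u\int_0^\theta g(y)\,dy\;=\;w_u\Big(g(\theta)-\frac1e\Big).
\]
Adding~\eqref{eq:beta} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take expectations over $\calH$ in Lemma~\ref{lem:edge}, multiply by $x_{uv}$, and sum over all edges:
\begin{equation}\label{eq:sum}
\Big(1-\frac1e\Big)\sum_{u,v}w_u x_{uv}
\;\le\;
\E\Big[\sum_v\beta_v\sum_u x_{uv}\;+\;\sum_{u,s}\alpha_{us}\sum_{v:\,s\in W_v}x_{uv}\Big].
\end{equation}
The coefficient of $\beta_v$ is at most $1$ by~\eqref{eq:lp}. The coefficient of $\alpha_{us}$ is at most $1$ by Lemma~\ref{lem:window}(ii) and~\eqref{eq:lp}. By~\eqref{eq:split}, the right-hand side is at most $\E[\ALG]$.
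\end{proof}

\section{Semi-Online Algorithm}
\label{sec:semi}

From now on all weights are $1$. Like the algorithms of~\cite{KPSSV}, ours has two phases.

\paragraph*{Preprocessing Phase}
Find a maximum matching $P$ in $H$, which we call the \emph{plan}. If $(u,s)\in P$, we say that request $s$ is \emph{planned} for $u$. We make no claim about the time needed to find $P$. The bound~\eqref{eq:plan} below holds for any plan, optimal or not.

\paragraph*{Online Phase}
No resource is held back for the plan. A planned request goes to its planned resource if that resource is available. Every other request is handled by Lazy Reranking, even if this spoils a later part of the plan. See Algorithm~\ref{alg:semi}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\For{$v\in V$ arriving online}{
  \eIf{$v$ is planned for a resource $u$ that is available}{
    Match $v$ to $u$ with rank $0$, and create no bans\;
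  }{
    Handle $v$ by Algorithm~\ref{alg:lazy}\;
  }
}
\caption{Semi-Online Matching: Online Phase.}
\label{alg:semi}
\end{algorithm}

\paragraph*{Analysis}
Say that a match $(u,s')$ of the algorithm \emph{covers} a pair $(u,s)\in P$ if $s'\in W_s$.

\begin{lemma}\label{lem:cover}
Every pair of $P$ is covered by exactly one match, and no match covers two pairs. In particular, $\ALG\ge|P|$.
\end{lemma}

\begin{proof}
Let $(u,s)\in P$. When $s$ arrives, either $u$ is busy with a request of $W_s$, or $s$ is matched to $u$. So the pair is covered. The cover is unique because $u$ is matched at most once in a window. For a fixed $s'$, the requests $s$ with $s'\in W_s$ lie in one window by Lemma~\ref{lem:window}(ii). Since $P$ is a matching, at most one of them is planned for $u$.
\end{proof}

We define $\alpha$ and $\beta$ from the winning ranks as before, so~\eqref{eq:split} still holds. In addition, we give a bonus $\gamma_{us}=1-2/e$ to every match $(u,s)$ that covers a pair of $P$, and set $\gamma_{us}=0$ otherwise. By Lemma~\ref{lem:cover}, the bonuses add up to $(1-2/e)|P|$.

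\begin{lemma}\label{lem:edge-semi}
For every edge $(u,v)$, Algorithm~\ref{alg:semi} satisfies
\[
\E\Big[\beta_v+\sum_{s\in W_v}(\alpha_{us}+\gamma_{us})\Big]\;\ge\;1-\frac1e .
\]
\end{lemma}

\begin{proof}
Condition on the history $\calH$ before $W_v$ and define eligibility as in Section~\ref{sec:proof}. The history determines which of two cases occurs.

Suppose first that some $s\in W_v$ is planned for $u$ and that $u$ is eligible for $s$. Let $(u,s')$ be the match that covers $(u,s)$. Request $s'$ is not old, since otherwise $u$ would be busy with an old request at time $t_s$. As $s'\le s$, it follows that $s'\in W_v$. Then
\[
\alpha_{us'}+\gamma_{us'}\;\ge\; g(0)+1-\frac2e\;=\;1-\frac1e .
\]

Now suppose there is no such $s$. Modify the frozen process by setting $y_r(s)=0$ for every $(r,s)\in P$. We check that the three lemmas of Section~\ref{sec:proof} still apply.
\begin{itemize}
\item Lemma~\ref{lem:frozen}: If $s$ is planned for one of its candidates, then this candidate wins with rank $0$ in both runs. The outcome is determined by the earlier transcript, so the step reveals nothing about the sets $\Pi_r$, and it creates no bans. All other steps are unchanged.
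\item Lemma~\ref{lem:monotone}: Its proof uses only that eligibility and bids are the same in the frozen and reduced processes. This is still true.
\item Lemma~\ref{lem:edge}: In the present case, $u$ has its original rank $y_u(s)$ for every request of $W_v$ for which it is eligible. So the proof is unchanged.
\end{itemize}
Thus the bound holds even without the bonuses.
\end{proof}

\begin{theorem}\label{thm:semi}
There is a randomized algorithm for semi-online bipartite matching with reusable resources that does not know $\delta$ and has competitive ratio at least
\[
\rho(\delta)=1-\delta+\Big(1-\frac1e\Big)\max(0,\,2\delta-1).
\]
\end{theorem}

\begin{proof}
Sum Lemma~\ref{lem:edge-semi} over the edges of a maximum matching of $G$. As in~\eqref{eq:sum}, each credit and each bonus is counted at most once. Hence
\[
\Big(1-\frac1e\Big)\nu(G)\;\le\;\E[\ALG]+\Big(1-\frac2e\Big)|P| .
\]
Rearranging and combining with Lemma~\ref{lem:cover},
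\begin{equation}\label{eq:plan}
\E[\ALG]\;\ge\;|P|+\Big(1-\frac1e\Big)\max\big(0,\ \nu(G)-2|P|\big).
\end{equation}
The theorem follows since $|P|=\nu(H)=(1-\delta)\nu(G)$.
\end{proof}

\section{Hardness}
\label{sec:hard}

Call a semi-online algorithm \emph{exact} if $\E[\ALG]=\nu(H)$ whenever there are no adversarial requests. The algorithms of~\cite{KPSSV} are exact for ordinary matching, and Algorithm~\ref{alg:semi} is exact by Lemma~\ref{lem:cover}. We show that Theorem~\ref{thm:semi} is tight for exact algorithms. Note that $\delta$ is always rational.

For integers $0\le k<m$, the \emph{chain} $C(m,k)$ has resources $u_1,\ldots,u_m$ and duration $D=m+1$. (Time can be rescaled to make $D$ any finite positive value.) It has two kinds of requests.
\begin{itemize}
\item For $1\le i\le m$, the predicted request $p_i$ arrives at time $i$. It is adjacent to $u_i$ and, if $i<m$, to $u_{i+1}$.
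\item For $0\le i\le k$, the adversarial request $a_i$ arrives at time $D+i$. It is adjacent only to $u_{i+1}$.
\end{itemize}
The predicted requests overlap one another, and all of them arrive before any adversarial request. Request $a_i$ overlaps $p_{i+1}$, but it arrives just as $p_i$ ends.

\begin{lemma}\label{lem:chain}
In $C(m,k)$ we have $\nu(H)=m$ and $\nu(G)=m+k$. A matching that serves every predicted request serves no adversarial request.
\end{lemma}

\begin{proof}
Each resource serves at most one predicted request. To serve them all, we must match $p_m$ to $u_m$, then $p_{m-1}$ to $u_{m-1}$, and so on. So $\nu(H)=m$, and in this matching $u_{i+1}$ is busy with $p_{i+1}$ when $a_i$ arrives.

In $G$, match $p_i$ to $u_{i+1}$ for $1\le i<m$, and match $a_i$ to $u_{i+1}$ for $0\le i\le k$. This serves $m+k$ requests. It is optimal because each of $u_2,\ldots,u_{k+1}$ can serve at most two requests, and every other resource at most one.
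\end{proof}

\begin{theorem}\label{thm:hard}
For every rational $\delta\in[0,1]$, no exact randomized algorithm has competitive ratio greater than $\rho(\delta)$ on the instances with parameter $\delta$.
\end{theorem}

\begin{proof}
Consider any instance consisting of a chain and possibly further resources whose requests are adversarial and arrive later. Until the last predicted request has been handled, the algorithm cannot distinguish this instance from the one with no adversarial requests. Being exact, it serves all predicted requests with probability $1$. By Lemma~\ref{lem:chain}, it earns exactly $m$ on the chain.

If $\delta<1/2$, choose $k<m$ with $k/(m+k)=\delta$. The ratio on $C(m,k)$ is $m/(m+k)=1-\delta$.

If $1/2\le\delta<1$, take a large integer $N$ for which $m=(1-\delta)N$ is an integer, and let $n=N-2m+1$. Use the chain $C(m,m-1)$ together with $n$ further resources. After the chain, at a single point in time, present the hard instance of~\cite{KVV} on these resources. It has a perfect matching, and any online algorithm matches at most $(1-1/e)n+o(n)$ of its requests in expectation. Then $\nu(G)=2m-1+n=N$ and $\nu(H)=(1-\delta)N$, while
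\[
\E[\ALG]\;\le\; m+\Big(1-\frac1e\Big)n+o(N)\;=\;\rho(\delta)N+o(N).
\]
Letting $N\to\infty$ proves the claim. For $\delta=1$, use the instance of~\cite{KVV} alone.
\end{proof}

\section{Extensions: Known $\delta$ and Imperfect Predictions}
\label{sec:ext}

\subsection{Algorithms That Know $\delta$}

An algorithm that is told $\delta$ can avoid the dip in $\rho$ by ignoring the predictions when $\delta>1/e$. For small $\delta$, however, this knowledge is of no use, and neither is the ability to match fractionally.

\begin{theorem}\label{thm:known}
If $\delta$ is given, there is a randomized algorithm with competitive ratio $\max(1-\delta,\,1-1/e)$. For every rational $\delta\le1/5$, no algorithm has ratio greater than $1-\delta$, even if it knows $\delta$ and may output a fractional matching.
\end{theorem}

\begin{proof}
For the first claim, run Algorithm~\ref{alg:semi} if $\delta\le1/e$ and Algorithm~\ref{alg:lazy} otherwise.

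For the second, let $q=2\delta/(1-\delta)\le1/2$, and choose $n$ so that $qn$ is an integer. Take $n$ disjoint copies of $C(2,1)$, running simultaneously. Keep the adversarial requests in a uniformly random set of $qn$ copies, which we call \emph{active}, and delete them from the other copies. By Lemma~\ref{lem:chain}, $\nu(H)=2n$ and $\nu(G)=2n+qn$. So every such instance has parameter $q/(2+q)=\delta$.

Fix a copy. Let $x_1$ and $x_2$ be the expected amounts of $p_1$ assigned to $u_1$ and $u_2$, so that $x_1+x_2\le1$. They do not depend on which copies are active, because $p_1$ arrives before all adversarial requests.
\begin{itemize}
\item If the copy is inactive, then $u_1$ earns $x_1$. Resource $u_2$ earns at most $1$, since $p_1$ and $p_2$ overlap.
\item If the copy is active, then $u_1$ earns at most $1$, since $p_1$ and $a_0$ overlap. Resource $u_2$ earns at most $x_2+1$, since $p_2$ and $a_1$ overlap.
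\end{itemize}
As $q\le1-q$, the expected value of the copy is at most
\[
(1-q)(1+x_1)+q(2+x_2)\;\le\;1+q+(1-q)(x_1+x_2)\;\le\;2 .
\]
So for some choice of active copies, $\E[\ALG]\le 2n=(1-\delta)\nu(G)$.
\end{proof}

Without reuse, the ratio $1-\delta+\Omega(\delta^2)$ is achievable~\cite{KPSSV}. Theorem~\ref{thm:known} shows that with reuse the second-order term disappears entirely.

\subsection{Predictions with Errors}

Finally, suppose that some predicted requests fail to arrive, or arrive with different times or neighbors, and that the algorithm does not know which. This is the analogue of the agnostic model of~\cite{KPSSV}. We run Algorithm~\ref{alg:semi} with one convention. An arriving request is treated as planned if it has the same times and neighbors as a planned request of $H$ that has not been seen yet.

\begin{theorem}\label{thm:agnostic}
Suppose that at most $d$ predicted requests are altered or missing, and that arbitrarily many other requests arrive. Without knowing $d$, Algorithm~\ref{alg:semi} always serves at least $\nu(H)-d$ requests. It serves at least $\nu(G)/2$ requests in expectation, and at least $(1-1/e)\nu(G)$ in expectation if no planned request appears.
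\end{theorem}

\begin{proof}
Let $P'$ be the set of pairs of the plan whose requests appear. It is a matching of $G$ that is determined by the input, and $|P'|\ge\nu(H)-d$. The online phase consults a pair of the plan only when its request arrives. So the run is the same as the run with plan $P'$, and Lemma~\ref{lem:cover} and~\eqref{eq:plan} hold for $P'$. The lemma gives the first claim. As a function of $|P'|$, the right-hand side of~\eqref{eq:plan} is minimized at $\nu(G)/2$, where it equals $\nu(G)/2$. At $|P'|=0$ it equals $(1-1/e)\nu(G)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKM}
G.~Aggarwal, G.~Goel, C.~Karande, and A.~Mehta.
Online vertex-weighted bipartite matching and single-bid budgeted allocations.
In \emph{SODA}, 2011.

\bibitem{BTW}
X.~Bei, Z.~G. Tang, and W.~Wu.
Beating one half for online bipartite matching with reusable resources.
arXiv:2610.01993, 2026.

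\bibitem{CGLB}
D.~Choo, T.~Gouleakis, C.~K. Ling, and A.~Bhattacharyya.
Online bipartite matching with imperfect advice.
In \emph{ICML}, 2024.

\bibitem{CJS}
D.~Choo, B.~Jin, and Y.~Shin.
Learning-augmented online bipartite fractional matching.
arXiv:2505.19252, 2025.

\bibitem{DFNSU}
S.~Delong, A.~Farhadi, R.~Niazadeh, B.~Sivan, and R.~Udwani.
Online bipartite matching with reusable resources.
\emph{Mathematics of Operations Research}, 2024. Preliminary version in \emph{EC}, 2022.

\bibitem{DJK}
N.~R. Devanur, K.~Jain, and R.~D. Kleinberg.
Randomized primal-dual analysis of RANKING for online bipartite matching.
In \emph{SODA}, 2013.

\bibitem{EKM}
H.~Esfandiari, N.~Korula, and V.~Mirrokni.
Allocation with traffic spikes: Mixing adversarial and stochastic models.
\emph{ACM Transactions on Economics and Computation}, 2018.

\bibitem{FNS}
Y.~Feng, R.~Niazadeh, and A.~Saberi.
Online assortment of reusable resources with exogenous replenishment.
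Manuscript, 2021.

\bibitem{GGISUW}
X.-Y. Gong, V.~Goyal, G.~N. Iyengar, D.~Simchi-Levi, R.~Udwani, and S.~Wang.
Online assortment optimization with reusable resources.
\emph{Management Science}, 2022.

\bibitem{GIU}
V.~Goyal, G.~Iyengar, and R.~Udwani.
Asymptotically optimal competitive ratio for online allocation of reusable resources.
arXiv:2002.02430, 2020.

\bibitem{HPYZ}
Z.~Huang, K.~Patton, P.~Yang, and J.~Zhao.
Online correlated exponential clocks.
arXiv:2611.11133, 2026.

\bibitem{HTW}
Z.~Huang, Z.~G. Tang, and D.~Wajc.
Online matching: A brief survey.
\emph{ACM SIGecom Exchanges}, 2024.

\bibitem{KVV}
R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani.
An optimal algorithm for on-line bipartite matching.
In \emph{STOC}, 1990.

\bibitem{KPSSV}
R.~Kumar, M.~Purohit, A.~Schild, Z.~Svitkina, and E.~Vee.
Semi-online bipartite matching.
In \emph{ITCS}, 2019. arXiv:1812.00134.

\bibitem{MNS}
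M.~Mahdian, H.~Nazerzadeh, and A.~Saberi.
Online optimization with uncertain information.
\emph{ACM Transactions on Algorithms}, 2012.

\bibitem{NU}
R.~Niazadeh and R.~Udwani.
Modern primal-dual frameworks for prior-free online resource allocation.
arXiv:2606.15501, 2026.

\end{thebibliography}

\end{document}
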